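# LOCALIZATION AT ALL ENERGIES IN THE LIFSHITZ MODEL WITH DILUTE RANDOMLY LOCATED IMPURITIES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an electron hopping between identical impurities located at the points of a Poisson process in $\mathbb R^d$, $d\ge2$. The hopping amplitude decays exponentially with distance, and there is no on-site disorder. All states of this model have long been expected to be localized when the density is low. We prove this. Below a positive density the whole spectrum, including the centre of the impurity band, is pure point, the eigenfunctions decay exponentially at a rate independent of the energy, and there is no diffusion.

## 1. Introduction

The theory of localization began with the absence of transport in a dilute impurity band. Anderson$^1$ modelled the disorder by random energies on the sites of a lattice. Lifshitz$^2$ considered identical impurities, whose positions are the only source of disorder. In its usual tight-binding form$^{3,4}$ his model is
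$$H=\sum_{x\ne y}e^{-|x-y|}\,|x\rangle\langle y| ,\tag{1.1}$$
where $x,y$ run over a Poisson process of density $\rho$. Physical arguments$^3$ and numerical work$^4$ indicate that all states are localized when $\rho$ is small.

For Anderson's model, complete localization at large disorder is classical$^{5-7}$. Recent preprints$^8$ treat weak disorder in two dimensions and the spectral edge for Bernoulli potentials. Less is known when the disorder is positional or off-diagonal and $d\ge2$. Localization holds at the bottom of the spectrum for Poisson potentials$^9$ and for the random displacement model$^{10}$, and at extreme energies for random hopping on a lattice$^{7,11}$. For Poisson point interactions the spectrum and the tail of the density of states have been found$^{12}$. These methods do not reach the centre of an impurity band, and we know of no proof of complete localization for (1.1). The purpose of this paper is to give one.

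The main difficulty is at energies near zero. One would like to treat the bonds with $e^{-|x-y|}\ll|E|$ as a perturbation. However small $\rho$ is, the remaining bonds percolate when $|E|$ is small enough, and at $E=0$ there is no diagonal term to expand around. Indeed, for off-diagonal disorder on the square lattice the states at the band centre appear to be critical$^{13}$. A second difficulty, present at all energies, is that $H$ is not monotone in the positions, so that the usual Wegner estimate is unavailable.

Pulé and Scrowston$^{14}$ met a related problem for delta impurities in a Landau band. They had one impurity of random strength in each unit square, but near the Landau level the strengths drop out of the matrix to which they reduce the problem. They divided the impurities into clusters of at most four, bounded the determinant of each cluster from below using the positivity of a Gram matrix, and obtained the Wegner estimate from the positions. Like them, we use clusters and obtain the Wegner estimate from the positions. Our proof has two new ingredients.

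First, our clusters are the cycles of the largest term of $\det(H-E)$. This term solves an assignment problem, whose dual is a packing of balls centred at the impurities$^{15}$. (A connection between strongly disordered hopping and optimal dimer coverings appears in Ref. 16.) The decay of the Green function is governed by the gaps between the balls, and we show that long chains of nearly touching balls are improbable. To do so we cut such a chain and attach a small triangle of impurities to the pieces. This is where the model differs from a bipartite one. The counting is reminiscent of the tree-graph bounds of percolation theory$^{17}$.

Second, to obtain a Wegner estimate we contract the impurities in each bad region towards a point. The contracted matrix is a Gram matrix whose spectrum we can locate, and Cartan's estimate carries this information back to the original configuration. The use of Cartan's estimate in place of monotonicity comes from the work of Bourgain, Goldstein and Schlag and of Bourgain$^{18}$.

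Our threshold density is not explicit. Gaussian amplitudes and amplitudes singular at the origin, such as $e^{-r}/r$, are not covered.

Section 2 defines the model. In Section 3 we find the spectrum, state the main theorem, and adapt the multiscale analysis of von Dreifus and Klein$^6$ so that it rests on two conditions, (P1) and (P2). These are proved in Sections 4 and 5. Section 6 completes the proof.

## 2. Definition and Self-adjointness of the Hamiltonian

Let $d\ge2$ and $t(r)=t_0(r)e^{-r}$, where $t_0$ is a polynomial with nonnegative coefficients and $t_0(0)=1$. We assume that the Fourier transform of $t(|x|)$ on $\mathbb R^d$ satisfies
$$\hat t(k)\ge c(1+|k|)^{-\nu}\tag{2.1}$$
for some $c,\nu>0$. This holds for $e^{-r}$ and for the hydrogenic amplitude $(1+r)e^{-r}$, whose transforms are positive multiples of $(1+|k|^2)^{-(d+1)/2}$ and $(1+|k|^2)^{-(d+3)/2}$.

We rescale lengths so that the impurities form a Poisson process $X$ of density one, and put $\beta=\rho^{-1/d}$. We always assume $\beta\ge1$. The Hamiltonian on $l^2(X)$ has matrix elements
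$$H(x,y)=t(\beta|x-y|)\quad(x\ne y),\qquad H(x,x)=0 .$$
Thus $0\le H(x,y)\le Ce^{-\beta|x-y|/2}$. For bounded $A$ let $X_A=X\cap A$, let $H_A$ be the restriction of $H$ to $l^2(X_A)$, and let $G_A=G_A(E)=(H_A-E)^{-1}$. In Sections 3–5 the constants $C,c$, and the meaning of "large" for a length scale, do not depend on $\beta$ or $E$.

We shall use the Mecke formula$^{19}$: for $F\ge0$,
$$\mathbb E\sum_{z_1,\dots,z_k\in X\ {\rm distinct}}F(z,X\setminus\{z_1,\dots,z_k\})=\int\mathbb E\,F(z,X)\,dz_1\cdots dz_k .\tag{2.2}$$

The following type of bound is familiar in interpolation theory$^{20}$.

**Lemma 2.1:** *If the points of a finite set have mutual distances at least $\varsigma\in(0,1]$, then the matrix $(t(|x-y|))$, diagonal included, is bounded below by $c\varsigma^\nu$.*

**Proof:** Let $\chi$ be smooth, radial and supported in the open unit ball, with $\chi(0)=1$. By (2.1) the Fourier transform of $\chi(\cdot/\varsigma)$ is at most $C\varsigma^{-\nu}\hat t$. Hence
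$$\|\xi\|^2=\sum_{x,y}\bar\xi_x\xi_y\,\chi((x-y)/\varsigma)\le C\varsigma^{-\nu}\sum_{x,y}\bar\xi_x\xi_y\,t(|x-y|).\qquad\square$$

**Lemma 2.2:** *With probability one, $H$ is essentially self-adjoint on the finitely supported vectors.*

**Proof:** Almost surely the unit cube at $z$ contains $O(\log(2+|z|))$ points. Let $\chi_n=\chi(\cdot/n)$. Schur's test gives $\|[H,\chi_n]\|=O(n^{-1}\log n)$. If $\psi\in l^2(X)$ and $H\psi=\pm i\psi$ pointwise, then $2|\langle\psi,\chi_n\psi\rangle|=|\langle\psi,[H,\chi_n]\psi\rangle|\to0$. Thus $\psi=0$. $\square$

We say that $X$ is *$L$-sparse near $V$* if every unit cube $\mathsf c$ of the integer grid contains at most $L+{\rm dist}(\mathsf c,V)$ points. If the diameter of $V$ is at most a fixed power of $L$, this fails with probability at most $e^{-L}$ for large $L$.

## 3. The Spectrum of $H$

**Lemma 3.1:** *With probability one, $\sigma(H)=[-1,\infty)$.*

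**Proof:** Lemma 2.1 gives $H\ge-1$. By ergodicity, $X$ contains arbitrarily accurate translates of any finite configuration, coupled arbitrarily weakly to the rest. So the eigenvalues of finite configurations belong to $\sigma(H)$. Pairs give $(-1,0)$, and the largest eigenvalue for $n$ points covers $(0,n-1)$ under dilation. $\square$

Our main result is the following.

**Theorem 3.2:** *There exist $\beta_0$ and $m>0$, depending only on $d$ and $t$, such that for each $\beta\ge\beta_0$, with probability one:*

*(a) the spectrum of $H$ is pure point;*

*(b) every eigenfunction satisfies $|\psi(x)|\le C_\psi e^{-m\beta|x|}$;*

*(c) for every $y\in X$ there is $C_y$ such that $\sup_{s\in\mathbb R}|\langle x|e^{-isH}|y\rangle|\le C_ye^{-|x|^{1/2}}$ for all $x\in X$.*

In the units of (1.1), the localization length is therefore at most $1/m$ for all energies and all $\rho\le\beta_0^{-d}$. By (c), all moments of the position of an electron started at an impurity remain bounded in time.

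We need a class of sets which is stable under the removal of cubes. An *$L$-cell* is a closed cube of the grid $L\mathbb Z^d$, where $L>4$ is an integer. For a cell $Q$ let $\Lambda_Q$ be the concentric open cube of side $3L$. Write $F^r$ for the closed $r$-neighbourhood of $F$ in the maximum norm. An *$L$-region* is a set
$$A=\mathbb R^d\setminus\bigcup_{Q\notin S}Q^{r_Q},$$
where $S$ is a finite set of cells and $0\le r_Q\le1$. An *$L$-box* is an $L$-region contained in some $\Lambda_Q$. Two cubes are called adjacent if they touch.

Intersections of $L$-regions are $L$-regions. So is $A\setminus F^r$, if $F$ is a union of cells and $r\le1$. An $L'$-region is an $L$-region if $L$ divides $L'$. By moving each coordinate towards the centre of the cell, one sees that
$$\text{each }z\in A\text{ is a vertex of an axis-parallel cube of side }L/4\text{ contained in }A.\tag{3.1}$$

**Definition.** *An $L$-box $A$ is $(m,E)$-regular if $E\notin\sigma(H_A)$ and*
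$$|G_A(x,y)|\le\exp\{\beta(L^{3/4}-m|x-y|)\}\quad\text{for all }x,y\in X_A .$$
*Otherwise it is $(m,E)$-singular.*

For $x\in X_U$ and $U\subset A$, the resolvent identity reads
$$G_A(x,y)=G_U(x,y)1_{y\in U}-\sum_{z\in X_A\setminus U}k(x,z)G_A(z,y),\qquad k(x,z)=\sum_{z'\in X_U}G_U(x,z')H(z',z).\tag{3.2}$$
A polynomially bounded solution of $H\psi=E\psi$ on $X_A$ satisfies the same identity without the first term.

**Lemma 3.3:** *Let $L$ be large, let $A$ be an $L$-region or $\mathbb R^d$, and let $0\le m'\le m-L^{-1/8}$ with $m\le1/4$. Suppose that $U=A\cap\Lambda_Q$ is $(m,E)$-regular and that $X$ is $L$-sparse near $U$. Then for $x\in X_A\cap Q$,*
$$\sum_{z\in X_A\setminus U}|k(x,z)|\,e^{\beta m'|x-z|}\le e^{-2\beta L^{3/4}}.$$

**Proof:** We have $|k(x,z)|\le CL^{d+1}e^{\beta L^{3/4}-\beta m|x-z|}$ and $|x-z|\ge L$. So the sum is at most $L^C\exp\{\beta(L^{3/4}-L^{7/8}/2)\}$. $\square$

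We shall prove the following two conditions.

**(P1)** *There is $m_0\in(0,1/4]$ with the following property. Given $p$, let $L$ be large and then let $\beta$ be large, depending on $L$ and $p$. Then there is $\Delta>0$ such that, for every $L$-box $A$ and every interval $I$ of length $\Delta$,*
$$\mathbb P\{A\text{ is }(m_0,E)\text{-regular for all }E\in I\}\ge1-L^{-p}.$$

**(P2)** *There is $\gamma=\gamma(d)$ with the following property. Given positive integers $\alpha,q$, let $l$ be large, $\beta\ge1$ and $E\in\mathbb R$. Suppose that every $l$-box is $(m_0/2,E)$-singular with probability at most $l^{-(d\alpha+d+2)}$. Then every $l$-region $A$ of diameter at most $l^\alpha$ satisfies*
$$\mathbb P\{\|G_A(E)\|>e^{\beta l^\gamma}\}\le l^{-q}.$$

The Wegner estimate (P2) is conditional, so it has to be produced in the course of the induction.

**Theorem 3.4:** *Assume* (P1) *and* (P2). *There exist $p>2d$, $\beta_0$, and scales $L_k\to\infty$ with $L_k^{3/2}\le L_{k+1}\le2L_k^{3/2}$, such that the following holds. For each $\beta\ge\beta_0$ there is $\Delta>0$ such that*
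$$\mathbb P\{\text{for some }E\in I,\ A\text{ and }A'\text{ are both }(m_0/2,E)\text{-singular}\}\le L_k^{-2p}\tag{3.3}$$
*for all $k$, all disjoint $L_k$-boxes $A,A'$, and all intervals $I$ of length $\Delta$.*

**Proof:** Choose $k_0$ with $(3/2)^{k_0}\ge2\gamma$, and put
$$\alpha=2^{k_0}+1,\qquad p=d\alpha+d+2,\qquad q=5p\alpha .$$
Let $L_k=2^{n_k}$, with $n_{k+1}=\lceil3n_k/2\rceil$ and $n_0$ large. Let $m_{k+1}=m_k-L_k^{-1/8}$, so that $m_k\ge m_0/2$. We prove (3.3) with $m_k$ in place of $m_0/2$. For $k\le k_0$ it follows from (P1) and independence. This fixes $\beta_0$ and $\Delta$.

Suppose it holds up to $k\ge k_0$. Write $L=L_k$, $L'=L_{k+1}$ and $l=L_{k-k_0}$. Applying the bound to an $l$-box and a distant translate gives the hypothesis of (P2) for every $E$. Hence, for $L$-regions $U$ of diameter at most $CL$,
$$\mathbb P\{\|G_U(E)\|>e^{\beta L^{1/2}}\}\le L^{-5p}\qquad(E\in\mathbb R).\tag{3.4}$$

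Let $A$ be an $L'$-box. Call an $L$-cell $Q$ *bad* if $A\cap\Lambda_Q$ is $(m_k,E)$-singular. Let $\mathcal F(A)$ consist of the intersections of $A$ with the interiors of connected unions of at most $3\cdot7^d$ cells. We claim that $A$ is $(m_{k+1},E)$-regular if

(i) $X$ is $L$-sparse near $A$;

(ii) there are no four bad cells with disjoint $\Lambda_Q$;

(iii) $\|G_U(E)\|\le e^{\beta L^{2/3}}$ for all $U\in\mathcal F(A)$.

By (ii), the bad cells and their neighbours number at most $3\cdot7^d$. Their connected components define sets $U_i\in\mathcal F(A)$. Fix $y\in X_A$, and let $\phi(x)$ be the distance from $y$ to $x$ when jumps within any one $U_i$ are free. Then $\phi$ is 1-Lipschitz, constant on each $U_i$, and
$$|x-y|-CL\le\phi(x)\le|x-y| .$$
Let $F_b$ and $F_g$ be the maxima of $|G_A(x,y)|e^{\beta m_{k+1}\phi(x)}$ over the points in bad cells and over the other points. By (3.2) and Lemma 3.3,
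$$F_g\le e^{\beta L^{3/4}}+e^{-2\beta L^{3/4}}(F_g+F_b).$$
For $x$ in a bad cell use (3.2) with the $U_i$ containing $x$. Points of bad cells outside $U_i$ are at distance at least $L$ from it. So (iii) gives
$$F_b\le L^Ce^{\beta L^{2/3}}\big(1+F_g+e^{-\beta L/8}F_b\big).$$
The homogeneous versions of these inequalities show that $H_A-E$ has no kernel, so $G_A$ exists. The inequalities themselves give $F_g,F_b\le3e^{2\beta L^{3/4}}$. Since $L'^{3/4}\ge L^{9/8}$, the claim follows.

If (ii) fails for some $E\in I$, then two independent events of the form (3.3) occur. This has probability at most $C(L'/L)^{4d}L^{-4p}\le CL^{2d-4p}$.

If (iii) fails for both $A$ and $A'$ at the same energy, then $\|G_U(E')\|>e^{\beta L^{1/2}}$ for some $U\in\mathcal F(A)$, some $U'\in\mathcal F(A')$ and some eigenvalue $E'$ of $H_{U'}$. The expected number of triples $(U,U',E')$ to be considered is at most $CL^{2d}$. Conditioning on $X_{A'}$ and using (3.4), we bound this probability by $CL^{2d-5p}$.

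As $p>2d$, these bounds and the probability that (i) fails add up to less than $L'^{-2p}$. $\square$

## 4. Proof of the Condition (P1)

For $|E|\le1$ write $|E|=e^{-\beta\ell}$ with $\ell\in[0,\infty]$. Put $\ell(x,y)=|x-y|$ for $x\ne y$, and $\ell(x,x)=\ell$. Up to polynomial factors the entries of $H-E$ have modulus $e^{-\beta\ell(x,y)}$. Lemmas 4.1–4.7 concern only these lengths. They do not involve $\beta$, and all their bounds are uniform in $\ell$.

Let $Y$ be a finite set with at least two points. A *packing* is a function $u:Y\to[0,\infty)$ whose *gaps*
$$g(x,y)=\ell(x,y)-u_x-u_y\qquad(x,y\in Y)$$
are nonnegative. Equivalently, the balls with centres $x$ and radii $u_x$ do not overlap, and $u_x\le\ell/2$. For a bijection $\tau$ between subsets of $Y$ put $\ell(\tau)=\sum\ell(x,\tau x)$ and $g(\tau)=\sum g(x,\tau x)$. Every permutation $\sigma$ of $Y$ satisfies
$$\ell(\sigma)=2\sum_xu_x+g(\sigma).\tag{4.1}$$
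Let $W=\min_\sigma\ell(\sigma)$. For $\ell=\infty$ the next lemma is in Ref. 15.

**Lemma 4.1:** *There is a packing with $2\sum u_x=W$.*

**Proof:** Linear programming duality for the assignment problem gives numbers with $v_x+v'_y\le\ell(x,y)$ and $\sum(v_x+v'_x)=W$. Then $u=(v+v')/2$ has nonnegative gaps and $2\sum u_x=W$. By (4.1), $g(\sigma)=0$ for a minimal $\sigma$.

Suppose $u_x<0$. Then $y=\sigma x\ne x$ and $u_y>|x-y|$. For $z\ne x,y$ we have $u_z\le|z-y|-u_y\le|z-x|$. So we may replace $(u_x,u_y)$ by $(0,|x-y|)$. Repeating this removes all negative values. $\square$

We call such packings *maximal*. They form a compact convex set. By (4.1), $g(\sigma)=0$ holds if and only if $\sigma$ is minimal and $u$ is maximal.

We call $Y$ *$\epsilon$-generic* if
$$\Big|\sum_{\{x,y\}}n_{xy}|x-y|+n_0\ell\Big|>4\epsilon$$
for all integers $|n_{xy}|\le4$, not all zero, and $|n_0|\le\#Y$. The sum is over pairs of distinct points, and the last term is omitted if $\ell=\infty$. This property passes to subsets.

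**Lemma 4.2:** *Let $V$ be a cube. For each $\ell$, $X_V$ is almost surely $0$-generic. The probability that it is $\epsilon$-generic tends to one as $\epsilon\to0$, uniformly in $\ell$.*

**Proof:** It suffices to fix the number of points, and then only finitely many sums $\sum n_{xy}|x-y|$ occur. Each is real analytic on the set of configurations of distinct points, which is connected since $d\ge2$. It is not constant, because it is not differentiable at $x=y$ if $n_{xy}\ne0$. So its distribution has no atoms, and its distribution function is uniformly continuous. $\square$

From now on configurations are $0$-generic. The minimal permutation is then unique up to reversal of cycles. It has no even cycle of length four or more, since the alternating sum of the edges of such a cycle would vanish. We call its cycles *clusters*. A cluster is either a *dimer*, consisting of two points, or an *odd cycle*, possibly a single point.

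The criterion $g(\sigma)=0$ shows that the following operations keep a packing maximal and leave the other clusters unchanged.

(R1) Delete a dimer.

(R2) Delete one point of an odd cycle. The rest of that cycle splits into dimers.

(R3) Add three mutually tangent balls of radii at most $\ell/2$ which overlap no other ball. Their centres form a new cluster.

In a three-point cluster $T=(z,z',z'')$, every maximal packing has
$$u_z=r(T):=\tfrac12\big(|z-z'|+|z-z''|-|z'-z''|\big).$$

Let $h$ be a large integer, and let $\kappa\ge d+1$ be an integer depending only on $d$, to be chosen in Lemma 4.5. Put
$$K=5\sqrt d\,h,\qquad N=h^\kappa,\qquad R=h^{\kappa+2},\qquad\delta=h^{-8d^2},\qquad\varsigma=\delta h^{-2d-2}.$$
The number $\epsilon\in(0,\varsigma]$ will be chosen in Lemma 4.4.

**Definitions.** A *chain* is a sequence $P=(a_1,b_1,\dots,a_n,b_n)$ of distinct points, with consecutive distances at most $K$, in which each $\{a_i,b_i\}$ is a dimer. We call it an *$N$-chain* if $n=N$. Put
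$$v(P)=\sum_{i\le n}|a_i-b_i|-\sum_{i<n}|b_i-a_{i+1}|,\qquad g(P)=\sum_{i<n}g(b_i,a_{i+1}).$$
Every maximal packing satisfies
$$u_{a_1}+u_{b_n}=v(P)+g(P).\tag{4.2}$$
The chain is *tight* for $u$ if $g(P)\le\epsilon$. If in addition $T=(z,z',z'')$ is a cluster and $g(b_n,z)\le\epsilon$, we call $(P,T)$ an *anchored chain* for $u$.

**Lemma 4.3:** *Let $Y'\subset Y$ be $\epsilon$-generic and let $x,y\in Y'$.*

*(a) At most one chain from $x$ to $y$ lies in $Y'$ and is tight for some maximal packing of $Y$.*

*(b) Up to the exchange of $z'$ and $z''$, at most one pair $(P,T)$ starting at $x$ lies in $Y'$ and is an anchored chain for some maximal packing of $Y$.*

**Proof:** Let minima be taken over all maximal packings. In (a), (4.2) shows that $0\le\min(u_x+u_y)-v(P)\le\epsilon$. Two different chains have different edge sets, so the difference of their values would violate genericity.

In (b), every maximal packing satisfies
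$$u_x=\big[v(P)-|b_n-z|+r(T)\big]+g(P)+g(b_n,z).$$
So the bracket lies in $[\min u_x-2\epsilon,\ \min u_x]$. The distances occurring in the bracket determine $P$, $z$ and $\{z',z''\}$. Twice the difference of two distinct brackets would again violate genericity. $\square$

We call the $R$-cells *blocks*. For a block $B$, let $B'$ and $B^*$ be the concentric cubes of sides $3R$ and $(20d+1)R$. A point $b\in X_{B^*}$ is *flat* if $X_{B^*}$ contains two further points $a,a'$, within distance $K$ of $b$, such that
$$|a-b|+|b-a'|<|a-a'|+3\delta .$$
The block $B$ is *tame* if

(T1) every $h$-cell in $B^*$ contains at most $2h^d$ points of $X$;

(T2) no ball of radius $h^{d+3}$ contains more than $h^{d+1/2}$ flat points;

(T3) $X_{B^*}$ is $\epsilon$-generic.

Tameness survives the deletion of points. The block is *full* if every $h$-cell in $B^*$ contains at least two points of $X$.

**Lemma 4.4:** *For each $\kappa$ one can choose $\epsilon=\epsilon(h)$ so that the probability that a block is tame and full tends to one as $h\to\infty$.*

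**Proof:** Fullness and (T1) fail with probability at most $CR^de^{-ch^d}$. For (T3) use Lemma 4.2.

Given $a$ and $a'$, the point $b$ in the definition of flatness lies in a spheroid of volume at most $CK^d\delta^{1/2}$. So the triples $(a,b,a')$ with $b$ in a given ball of radius $2h^{d+3}$ have measure at most $Ch^{d(d+3)}K^{2d}\delta^{1/2}\le C/h$. If (T1) holds and (T2) fails, one of $CR^d$ such balls contains $c\sqrt h$ flat points more than $2K$ apart. Their triples are disjoint, so by (2.2) this has probability at most $CR^d(C/h)^{c\sqrt h}$. $\square$

Now fix an $L$-box $A$ with $L\ge R$. Packings, clusters and chains will be those of $X_A$. The next lemma is the central step.

**Lemma 4.5:** *Let $B_1,\dots,B_n$ be blocks with disjoint $B_i^*$. Let $Z_n$ be the expected number of tuples of $N$-chains $\Gamma_i\subset B_i'$, $i\le n$, which are tight for a common maximal packing, counted on the event that all the $B_i$ are tame. For suitable $\kappa=\kappa(d)$ and all large $h$,*
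$$Z_n\le R^{-(d+1)n}.$$

**Proof:** Put $Z_0=1$ and $j=4d+1$. We compare $Z_n$ with $Z_{n-1}$ by changing the configuration in $B_n^*$ only. In this proof the exponent in $h^{O(1)}$ depends on $d$ but not on $\kappa$.

A *system* of a configuration, in which $B_1,\dots,B_n$ are tame, is a tuple $\mathbf S=(\Gamma_1,\dots,\Gamma_{n-1},P_0,\dots,P_j)$ with the following properties:

- each $\Gamma_i$ is an $N$-chain in $B_i'$;
- the $P_s$ are disjoint chains in $B_n'$, running from $x_s$ to $y_s$, with $|x_{s+1}-y_s|\le3K$;
- the set $\mathcal U(\mathbf S)$ of maximal packings for which all these chains are tight, and $\delta\le u_{y_s}\le K$ for all $s$, is not empty.

The set $\mathcal U(\mathbf S)$ is compact and convex. We associate with it the convex body
$$\mathcal C(\mathbf S)=\{(u_{y_0},\dots,u_{y_j}):u\in\mathcal U(\mathbf S)\}+[0,\epsilon]^{j+1}.$$

*Step 1: cutting.* Take a tuple counted in $Z_n$, a corresponding packing $u$, and write $\Gamma_n=(a_1,\dots,b_N)$. For $i<N$,
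$$2u_{b_i}\ge|a_i-b_i|+|b_i-a_{i+1}|-|a_i-a_{i+1}|-\epsilon .$$
So $u_{b_i}\ge\delta$ unless $b_i$ is flat. Any $h^{d+1}$ consecutive dimers lie in a ball of radius $h^{d+3}$. By (T2), at least $N/2$ indices $1<i<N$ therefore have $u_{b_{i-1}},u_{b_i}\ge\delta$.

Choose $j+1$ of these indices, no two consecutive. There are at least $cN^{j+1}$ choices. Delete the corresponding dimers. This breaks $\Gamma_n$ into chains $P_0,\dots,P_j$ and a tail, and by (R1) we obtain a system $\mathbf S$ of the reduced configuration. Let $(a^s,b^s)$ be the deleted dimer following $P_s$. By Lemma 4.3(a) the tail is determined by the last point of $\Gamma_n$. Hence each pair consisting of $\mathbf S$ and the deleted dimers arises at most $CR^d$ times.

We now bound the measure of the possible deleted dimers, given the reduced configuration and $\mathbf S$. For $0\le s<j$, (4.2) gives
$$\phi_s:=|y_s-a^s|-|a^s-b^s|+|b^s-x_{s+1}|-v(P_{s+1})=u_{y_s}-u_{y_{s+1}}+e_s ,$$
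where $e_s=g(y_s,a^s)+g(b^s,x_{s+1})+g(P_{s+1})\ge0$ and $\sum e_s\le\epsilon$. Let $D:\mathbb R^{j+1}\to\mathbb R^j$ be given by $(Dw)_s=w_s-w_{s+1}$. Taking $w_s=u_{y_s}+\sum_{s\le s'<j}e_{s'}$, we see that $\phi\in D\mathcal C(\mathbf S)$.

Fix $y=y_s$ and $b=b^s$, and put $f(a)=r-r'$ with $r=|a-y|$, $r'=|a-b|$. The derivative of $f$ in the direction of $b-y$ is
$$\frac{r+r'}{|b-y|}\cdot\frac{|b-y|^2-f^2}{2rr'}\ \ge0 .$$
At the points $a^s$ which occur we have $r,r'\le K$ and $|b-y|-|f|\ge2\min(u_y,u_b)-\epsilon\ge\delta$. There the derivative is at least $\delta^2/(2K^2)$. So the image under $f$ of Lebesgue measure on these points has density at most $CK^{d+1}\delta^{-2}$. The points $b^0,\dots,b^j$ and $a^j$ range over balls of radius $2K$. By (2.2),
$$N^{j+1}Z_n\le R^dh^{O(1)}\ \mathbb E\sum_{\mathbf S}|D\mathcal C(\mathbf S)| .\tag{4.3}$$

*Step 2: projection.* Let $\pi_s$ omit the coordinate $s$, and let $\mathbf n$ be the outer unit normal of $\mathcal C=\mathcal C(\mathbf S)$. By Cauchy's formula, the projection of a convex body along a unit vector $e$ has volume $\frac12\int_{\partial\mathcal C}|\mathbf n\cdot e|$. The map $D$ has kernel spanned by $(1,\dots,1)$ and Jacobian $\sqrt{j+1}$. Hence
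$$|D\mathcal C|=\tfrac12\int_{\partial\mathcal C}\Big|\sum_s\mathbf n_s\Big|\le\sum_{s=0}^j|\pi_s\mathcal C| .\tag{4.4}$$

*Step 3: anchoring.* Fix $s_0$. Let $\mathcal T(\mathbf S)$ be the set of families $(T_s)_{s\ne s_0}$ of triples in $A$, with $T_s$ within distance $2K$ of $y_s$, such that some $u\in\mathcal U(\mathbf S)$ extends by (R3) to a packing for which every $(P_s,T_s)$ is anchored. We claim that
$$|\mathcal T(\mathbf S)|\ge h^{-O(1)}|\pi_{s_0}\mathcal C(\mathbf S)| .\tag{4.5}$$

Given $w\in\pi_{s_0}\mathcal C$, choose $u\in\mathcal U(\mathbf S)$ with $0\le w_s-u_{y_s}\le\epsilon$ for $s\ne s_0$. Let $y=y_s$. Call a unit vector $e$ *free* if the ball of radius $10\varsigma$ about $y+u_ye$ lies in $A$ and meets no closed ball of the packing except that of $y$.

By (3.1), the first requirement holds on a fixed solid angle. At most $Ch^d$ balls come within distance one of the ball of $y$: this follows from (T1) for those of radius at most $K$, and from disjointness for the others. Each of them lies beyond a tangent plane of the ball of $y$, and so excludes only a cap of angular radius $C(\varsigma/\delta)^{1/2}=Ch^{-d-1}$. Thus the free directions have measure at least $c$.

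For a free $e$, choose vectors $\xi',\xi''$ with
$$|\xi'-\xi''|\le|\xi'|,|\xi''|\le\varsigma,\qquad\xi'\cdot e\ge0,\quad\xi''\cdot e\ge0 .$$
These pairs have measure $c\varsigma^{2d}$. Let $T_s=(z,z+\xi',z+\xi'')$ with $z=y+(w_s+r(T_s))e$. Here $r(T_s)$ depends only on $\xi',\xi''$.

Of the three mutually tangent balls centred on $T_s$, that of $z$ is the largest. Therefore none of them overlaps the ball of $y$, and $g(y,z)=w_s-u_y\le\epsilon$. They lie within $4\varsigma$ of $y+u_ye$, so they avoid the other old balls and the other new triples. Their radii are at most $\varsigma\le u_y\le\ell/2$. Thus $(T_s)\in\mathcal T(\mathbf S)$. For fixed $\xi',\xi''$ we have $dz\ge\delta^{d-1}dw_s\,de$, and Fubini's theorem gives (4.5).

*Step 4: counting.* By (2.2), $\mathbb E\sum_{\mathbf S}|\mathcal T(\mathbf S)|$ is the expected number of pairs $(\mathbf S,\mathbf T)$ such that $\mathbf T$ consists of points of $X$, $\mathbf S$ is a system of $X\setminus\mathbf T$, and $\mathbf T\in\mathcal T(\mathbf S)$. By (R3), the tuple $(\Gamma_1,\dots,\Gamma_{n-1})$ of such a pair is counted in $Z_{n-1}$ for the configuration $X$. We bound the number of choices for the rest of the pair.

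Suppose there is one such pair $(\mathbf S^0,\mathbf T^0)$. Then $Y'=(X_A\cap B_n^*)\setminus\mathbf T^0$ is $\epsilon$-generic and satisfies (T1). Every cluster of $X_A$ contained in $B_n^*$ either lies in $Y'$ or is one of the $j$ triples of $\mathbf T^0$.

There are at most $CR^d$ choices of $x_0$. Given $x_s$ with $s\ne s_0$, Lemma 4.3(b) allows at most two pairs $(P_s,T_s)$ in $Y'$. If instead $T_s$ is one of the triples of $\mathbf T^0$, there are at most $Ch^d$ choices of $y_s$, and Lemma 4.3(a) then determines $P_s$. For $s=s_0$ there are at most $CR^d$ choices of $y_s$, which again determines $P_s$. Given $y_s$, there are at most $Ch^d$ choices of $x_{s+1}$. Hence
$$\mathbb E\sum_{\mathbf S}|\mathcal T(\mathbf S)|\le R^{2d}h^{O(1)}Z_{n-1}.\tag{4.6}$$

Since $N=R/h^2$ and $j+1=4d+2$, (4.3)–(4.6) give $Z_n\le R^{-d-2}h^{O(1)}Z_{n-1}$. Choose $\kappa$ larger than the last exponent. $\square$

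An *arc* is a sequence of $2N+1$ distinct consecutive points of an odd cycle, with consecutive distances at most $K$. Given a maximal packing, a block $B$ is *crossed* if $B'$ contains an arc or a tight $N$-chain. It is *wild* if it is crossed, or not tame, or not full.

**Lemma 4.6:** *For every $\theta>0$ one can choose $h$ so that, for large $L$, the following holds with probability at least $1-e^{-L^{1/4}}$. For every maximal packing, every connected set of $n\ge L^{1/3}$ blocks which meets $A$ contains at most $\theta n$ wild blocks.*

**Proof:** Suppose that $k$ given blocks with disjoint $B^*$ are tame and crossed for a common packing. Select an arc or a tight $N$-chain in each $B'$. From each odd cycle so used, delete the first point of one of its selected arcs. By (R2), each selected arc now contains an $N$-chain with zero gap. At most one point is deleted from each $B'$. By (2.2) and Lemma 4.5, the event has probability at most
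$$(1+|B'|)^kR^{-(d+1)k}\le(C/R)^k .$$

There are at most $L^dC^n$ connected sets of $n$ blocks meeting $A$. If one of them has more than $\theta n$ wild blocks, it contains at least $c\theta n$ blocks with disjoint $B^*$ such that either all are tame and crossed, or none is both tame and full. By the bound above, Lemma 4.4 and independence, this has probability at most $2^{n+1}\varepsilon_h^{c\theta n}$, where $\varepsilon_h\to0$ as $h\to\infty$. Take $h$ large and sum over $n$. $\square$

**Lemma 4.7:** *There is $m_0\in(0,1/4]$ such that, for large $L$ and every nonempty $L$-box $A$, the following holds with probability at least $1-2e^{-L^{1/4}}$. The set $X_A$ has at least two points, and every maximal packing satisfies $u\le\sqrt d\,L^{1/3}$ and*
$$g(\tau)\ge m_0\big(|x-y|-L^{1/2}\big)$$
*for all $x,y\in X_A$ and all bijections $\tau:X_A\setminus\{x\}\to X_A\setminus\{y\}$.*

**Proof:** We work on the event of Lemma 4.6, with $\theta=\theta(d)$ chosen below. We may also assume that every axis-parallel cube of side $L^{1/3}$ in $A$ contains two points. The bound on $u$ then follows from (3.1).

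Let $|x-y|\ge L^{1/2}$ and let $\sigma$ be minimal. Define a walk by
$$z_0=x,\qquad z_{2i+1}=\sigma z_{2i},\qquad z_{2i+2}=\tau^{-1}z_{2i+1},$$
stopping when $z_{2i+1}=y$. The map $\tau^{-1}\sigma$ is injective and never takes the value $x$. So the points of even index are distinct, as are those of odd index, and the walk does stop. In particular $z_{i+2}\ne z_i$. The gaps of its steps add up to at most $g(\tau)$. Joining consecutive points gives a polygon from $x$ to $y$.

Call a ball of the packing *large* if its radius is at least $4\sqrt dR$. Call a large ball *relevant* if the concentric ball of three times the radius meets the polygon. Let $\mathcal A$ be the set of blocks which meet the polygon or a tripled relevant ball. It is connected. Let $n$ be its size and $n_w$ the number of its wild blocks. Then $n\ge|x-y|/(\sqrt dR)\ge L^{1/3}$. We shall show that
$$n\le C_1\big(n_w+g(\tau)/\epsilon\big),\tag{4.7}$$
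where $C_1$ depends only on $d$. With $\theta=1/(2C_1)$ this gives $g(\tau)\ge\theta\epsilon n$, which proves the lemma.

By (3.1), a large ball of radius $r$ has in its interior at least $c(r/R)^d$ blocks which lie in $A$ and avoid its centre. These are empty, hence wild. Since the balls are disjoint, the number $n_1$ of blocks meeting tripled relevant balls is at most $Cn_w$.

Let $n_2$ be the number of the other blocks which contain a point of the walk. Let $B$ be one of these which is not wild. We claim that the steps having an end in $B'$ have total gap greater than $\epsilon$.

First we note that
$$z\in X_A\cap B',\quad g(z,z')\le\epsilon\quad\Longrightarrow\quad|z-z'|\le K.\tag{4.8}$$
Indeed, fullness and (3.1) bound by $2\sqrt d\,h$ the radius of each point of $B^*$ at distance at least $2h$ from its boundary. The ball of $z'$ is not large, since otherwise its triple would contain $B$. So $z'$ is also such a point, and (4.8) follows.

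Suppose the claim is false. Read forwards or backwards, the walk has a portion leading from $B$ out of $B'$ by steps of length at most $K$. In this portion take two stretches of $2N+1$ steps, starting at distances about $R/3$ and $2R/3$ from $B$ in the maximum norm. Since $NK=o(R)$, their $(2N+1)K$-neighbourhoods are disjoint and lie in $B'$.

If a stretch repeats a point, it contains a loop or a simple cycle of length at least three. If it meets an odd cycle of $\sigma$, then by (4.8) and the absence of arcs that cycle lies in the neighbourhood of the stretch. One of these two cases occurs, since otherwise the stretch contains a tight $N$-chain.

We thus obtain two disjoint cycles (possibly loops) joined by a simple path, all in $B'$, with total gap at most $\epsilon$. If one cycle is even, give its edges alternating coefficients $\pm1$. Otherwise use alternating coefficients $\pm1$ on both cycles and $\pm2$ on the path. In either case the signs can be chosen so that all radii cancel. Then
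$$\Big|\sum_en_e\ell(e)\Big|=\Big|\sum_en_eg(e)\Big|\le2\epsilon,$$
which contradicts (T3). This proves the claim.

Each step has an end in a bounded number of the cubes $B'$, so $n_2\le n_w+Cg(\tau)/\epsilon$.

Any remaining block of $\mathcal A$ meets a segment $[z,z']$ of the polygon. Either it is within distance $CR$ of a block counted in $n_1+n_2$, or it meets the part of the segment at distance at least $R$ from both end balls. That part is empty unless $g(z,z')\ge2R$, and it meets at most $Cg(z,z')$ blocks. This proves (4.7). $\square$

**Proof of (P1):** Let $A\subset\Lambda_Q$ be nonempty and fix $E$ with $|E|\le1$. By Lemmas 4.2 and 4.7 there is $\epsilon_1=\epsilon_1(L,p)>0$ such that the following hold with probability at least $1-L^{-p}$: the conclusion of Lemma 4.7, the bound $n:=\#X_A\le2(3L)^d$, and $\epsilon_1$-genericity of $X_A$.

On this event the minimal permutations differ only by reversal of cycles. They therefore contribute equal terms to $\det(H_A-E)$, each of modulus at least $e^{-\beta W}$. By genericity every other permutation has length at least $W+\epsilon_1$. Hence, if $\beta$ is large depending only on $L$ and $p$,
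$$|\det(H_A-E)|\ge e^{-\beta W}\big(1-n!\,(C\beta L)^{Cn}e^{-\beta\epsilon_1}\big)\ge\tfrac12e^{-\beta W}.$$
The cofactor of the entry $(x,y)$ is a sum over bijections $\tau$ as in Lemma 4.7, and $\ell(\tau)=W-u_x-u_y+g(\tau)$. Cramer's rule gives
$$|G_A(x,y)|\le\exp\{\beta(2L^{1/2}-m_0|x-y|)\}.\tag{4.9}$$

For $|E|>1$ use the event belonging to $\ell=0$. All distances then exceed $4\epsilon_1$, so $\sum_yH_A(x,y)e^{\beta m_0|x-y|}\le1/2$ for large $\beta$. The Neumann series gives (4.9) again.

Finally, by (4.9), the bound on $n$ and the resolvent identity, $A$ is $(m_0,E')$-regular whenever $|E'-E|\le\Delta$, where $\Delta>0$ depends only on $\beta$ and $L$. $\square$

## 5. Proof of the Condition (P2)

We first show that a strongly contracted group of impurities is not resonant. Throughout this section $l$ is large.

**Lemma 5.1:** *For every $E$ there is $s\in(0,e^{-l^{1/4}}]$ with the following property. Let $Y$ have $n$ points, $2\le n\le l^{d+2}$, with mutual distances between $e^{-l^{1/4}}$ and $l^2$. Then the matrix $M=(t(s|x-y|)1_{x\ne y})_{x,y\in Y}$ satisfies $\|(M-E)^{-1}\|\le e^{l^{1/2}}$.*

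**Proof:** The matrix $M+1$ differs in norm by at most $Csl^{d+4}$ from the matrix of ones, whose eigenvalues are $0,\dots,0,n$. By Lemma 2.1, the $n-1$ small eigenvalues of $M+1$ are at least $c(se^{-l^{1/4}})^\nu$. Since the trace is $n$, the largest eigenvalue is less than $n$ by at least the same amount. So every eigenvalue $\mu$ of $M$ satisfies
$$c\,(se^{-l^{1/4}})^\nu\le{\rm dist}(\mu,\mathbb Z)\le Csl^{d+4}.$$
Take $s=e^{-l^{1/4}}$ if ${\rm dist}(E,\mathbb Z)\le e^{-l^{1/3}}$, and $s=e^{-2l^{1/3}}$ otherwise. $\square$

We use Cartan's estimate in the following form$^{21}$. Suppose that $f$ is analytic for $|w-a|\le6r$, with $|f|\le e^M$ there and $|f(a)|\ge e^{-M}$. Then, for $0<\zeta\le1/2$, we have $|f(w)|\ge\zeta^{CM}$ in $|w-a|\le r$, outside discs whose radii sum to at most $\zeta r$. The constant $C$ is absolute.

For $0\le a\le1$ put $\varrho(a)=(1-a+l^{-d-3})/(4\sqrt d)$. Let $\mathcal O$ be the union of the discs $|w-a|\le\varrho(a)$.

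**Lemma 5.2:** *There is $\gamma_0=\gamma_0(d)$ with the following property. Suppose that $f$ is analytic on $\mathcal O$, that $|f|\le e^M$ there, and that $|f(w_0)|\ge e^{-M}$ for some $w_0\in[0,e^{-l^{1/4}}]$. Then $|f|\ge\exp(-l^{\gamma_0}M)$ on $[0,1]$, outside a set of measure at most $e^{-l^{d+1}}$.*

**Proof:** Start with $a_0=w_0$ and put $r_i=\varrho(a_i)/6$. As long as $a_i+r_i<1$, Cartan's estimate with $\zeta=1/8$ provides $a_{i+1}\in[a_i+r_i/2,a_i+r_i]$, and inductively $|f(a_i)|\ge\exp(-C^iM)$.

The quantity $1-a_i+l^{-d-3}$ decreases geometrically, so the process stops after at most $C(d)\log l$ steps. The intervals $[a_i-r_i,a_i+r_i]$ cover $[0,1]$. Apply the estimate once more at each $a_i$, with $\zeta=e^{-2l^{d+1}}$. $\square$

**Proof of (P2):** Constants $C$ may now depend on $\alpha$ and $q$. We may assume that

- $X$ is $l$-sparse near $A$;
- the points of $X_A$ are at least $e^{-l^{1/4}}$ apart;
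- every $l$-cell meeting $A$ contains at least two points of $X_A$.

These fail with probability smaller than any power of $l$. Sparseness gives $\|H_A\|\le Cl$, so we may also assume $|E|\le l^2$.

*Step 1: isolating the bad cells.* Let $\eta=l^{-d-1}$. Call a cell $Q$ meeting $A$ *bad* if $(A\setminus F^r)\cap\Lambda_Q$ is $(m_0/2,E)$-singular for some union $F$ of cells, possibly empty, and some $r\in\eta\mathbb Z\cap[0,1]$. At most $Cl^{d+1}$ boxes occur here, so $Q$ is bad with probability at most $Cl^{-d\alpha-1}$. Hence, outside probability $Cl^{-q-1}$, there are no $q+1$ bad cells with disjoint $\Lambda_Q$.

The bad cells are then covered by at most $q$ cubes of side $5l$ centred on bad cells. Whenever two cubes touch, replace them by a smallest cube of cells containing both. We end with cubes $F_i$ of sides between $5l$ and $5ql$, at mutual distances at least $l$. Let $F$ be their union.

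The shell $F^1\setminus F$ contains at most $Cl^d$ points of $X_A$. So for some $r\in\eta\mathbb Z\cap(0,1]$ the shell $F^r\setminus F^{r-\eta}$ contains none. Put $A^o=A\setminus F^r$ and $V_i=F_i^{r-\eta}$. The box $A^o\cap\Lambda_Q$ is regular for every cell $Q$ meeting $A^o$. As in the proof of Theorem 3.4, (3.2) and Lemma 3.3 show that $G_{A^o}$ exists and has entries at most $2e^{\beta l^{3/4}}$ in modulus. Thus
$$\|G_{A^o}\|\le e^{2\beta l^{3/4}},\qquad\#X_{A^o}\le l^C.\tag{5.1}$$
If $F$ is empty we are done.

There are at most $l^C$ pairs $(F,r)$. Fix one, and fix an outer configuration $X_{A^o}$ satisfying (5.1). Call a configuration $Y\subset\bigcup V_i$ *admissible* if it has at most $l^{d+2}$ points, at least two in each $V_i$, with mutual distances at least $e^{-l^{1/4}}$. The actual inner configuration is admissible under our assumptions. Call $Y$ *resonant* if the resolvent on $Y\cup X_{A^o}$ has norm greater than $e^{\beta l^\gamma}$, where $\gamma=\gamma_0+d+5$. It remains to bound the probability that a Poisson configuration in $A\cap\bigcup V_i$ is admissible and resonant.

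*Step 2: contraction.* Let $V_i$ have centre $o_i$ and side $2\lambda_i$. Given an admissible $Y$ with $n$ points, put
$$x(w)=o_i+w(x-o_i)\qquad(x\in Y\cap V_i),$$
and keep the outer points fixed. Write $Y(w)$ for the contracted configuration. We claim that the Hamiltonian extends analytically from $0<w\le1$ to $\mathcal O$.

Within one cube the entries are $t(\beta w|x-y|)$. These are entire, and bounded by $e^{C\beta l}$ on $\mathcal O$. Now let $x\in V_i$. Let $y$ be an outer point, in which case put $\lambda=\lambda_i$, or a point of another cube $V_{i'}$, in which case put $\lambda=\lambda_i+\lambda_{i'}$. For $0\le a\le1$ the vector $v=x(a)-y(a)$ has length at least $\eta+(1-a)\lambda$. If $|w-a|\le\varrho(a)$, then $x(w)-y(w)=v+\xi$ with
$$|\xi|\le\sqrt d\,\lambda\varrho(a)\le|v|/4 .$$
So $\sum_k(v_k+\xi_k)^2$ has positive real part. Its principal square root continues the distance analytically, and the corresponding entry is bounded by $t_0(C\beta l^\alpha)\le e^{\beta l}$. This proves the claim.

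Let $H_{\rm in}(w)$ be the inner block and $J(w)$ the coupling to the outer points. Consider the Schur complement and its determinant,
$$S(w)=H_{\rm in}(w)-E-J(w)^TG_{A^o}J(w),\qquad f(w)=\det S(w).$$
On $\mathcal O$ we have $\|S\|\le e^{C\beta l}$, and hence $|f|\le e^M$ with $M=\beta l^{d+4}$.

Let $w_0=s/\beta$, with $s$ from Lemma 5.1. At $w_0$ that lemma applies to the block of each cube. All other distances from inner points are at least $l$, so by (5.1) the rest of $S(w_0)$ has norm at most $l^Ce^{2\beta l^{3/4}-\beta l/2}$. Therefore $\|S(w_0)^{-1}\|\le2e^{l^{1/2}}$ and $|f(w_0)|\ge e^{-M}$.

We have $\|S^{-1}\|\le\|S\|^{n-1}/|f|$, and the full resolvent has norm at most $e^{C\beta l}(1+\|S^{-1}\|)$. Lemma 5.2 now gives, for every admissible $Y$,
$$\big|\{w\in(0,1]:Y(w)\text{ is resonant}\}\big|\le e^{-l^{d+1}}.\tag{5.2}$$

*Step 3: averaging.* The Poisson process in $A\cap\bigcup V_i$ is the process in $\bigcup V_i$ conditioned on an event of probability at least $e^{-Cl^d}$. So we may use the latter, at the cost of a factor $e^{Cl^d}$.

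Fix the number of points in each $V_i$, with total $n\le l^{d+2}$. The configuration is then uniform in a convex product set of dimension $nd$. It can be written as $Y(w)$, where $Y$ lies on the boundary of that set, and $w\in(0,1]$ is independent of $Y$ with density $nd\,w^{nd-1}\le nd$. If $Y(w)$ is admissible, so is $Y$. By (5.2), the required probability, summed over $(F,r)$, is at most
$$l^Ce^{Cl^d}e^{-l^{d+1}} .$$
Adding the probabilities discarded earlier, we obtain (P2). $\square$

## 6. Proof of Theorem 3.2

Fix $\beta\ge\beta_0$ and put $m_1=m_0/4$. Let $\Omega_k$ be the event that $X$ is $L_k$-sparse near $\{|x|\le2L_k^2\}$ and that the following holds for every $E\in\mathbb R$. Among the cubes $\Lambda_Q$, where $Q$ is an $L_k$-cell meeting $\{|x|\le L_k^2\}$, no two disjoint ones are both $(m_0/2,E)$-singular.

For $|E|>L_k^2$, sparseness and the Neumann series make all these cubes regular. Covering the remaining energies by intervals of length $\Delta$, we obtain from Theorem 3.4
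$$\mathbb P(\Omega_k^c)\le C_\beta L_k^{2+2d-2p}+e^{-L_k}.$$
This is summable, so almost surely $\Omega_k$ holds for all large $k$. Fix such a configuration. Let $\Lambda_k(x)$ be the cube $\Lambda_Q$ of the $L_k$-cell containing $x$.

Let $\psi$ be a polynomially bounded solution of $H\psi=E\psi$. If $k$ is large, $|x|\le L_k^2$ and $\Lambda_k(x)$ is regular, then Lemma 3.3 gives
$$|\psi(x)|\le\tfrac12\sup_{|z-x|\ge L_k}e^{-\beta m_1|z-x|}|\psi(z)| .\tag{6.1}$$
Suppose $\psi(y)\ne0$. By (6.1), $\Lambda_k(y)$ is singular for all large $k$. Consequently $\Lambda_k(x)$ is regular whenever $5\sqrt dL_k\le|x|\le L_k^2$.

Given $x_0$ far from the origin, choose $k$ with
$$10\sqrt dL_k\le|x_0|<10\sqrt dL_{k+1}.\tag{6.2}$$
The function $|\psi(x)|e^{-\beta m_1|x-x_0|}$ attains a positive maximum. By (6.1) it cannot do so where $|x-x_0|\le|x_0|/2$. Hence
$$|\psi(x_0)|\le\sup_{|x-x_0|\ge|x_0|/2}|\psi(x)|e^{-\beta m_1|x-x_0|}\le C_\psi e^{-\beta m_1|x_0|/3}.$$
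Thus every polynomially bounded solution decays exponentially. This proves (b), with $m=m_0/12$.

Let $\Pi(\cdot)$ be the spectral projections of $H$, let $\langle x\rangle=1+|x|$, and put
$$\mu(\cdot)=\sum_{x\in X}\langle x\rangle^{-2d}\langle x|\Pi(\cdot)|x\rangle .$$
This measure is almost surely finite, and it has the same null sets as $\Pi$. By the Radon–Nikodym theorem, $\langle x|\Pi(dE)|y\rangle=\Pi_E(x,y)\mu(dE)$. For $\mu$-almost every $E$ the kernel $\Pi_E$ is symmetric and nonzero, it is bounded by $\langle x\rangle^d\langle y\rangle^d$, and it solves $H\psi=E\psi$ in each variable. By what we have just shown, $\mu$-almost every $E$ is an eigenvalue. There are only countably many eigenvalues, and (a) follows.

For (c) we argue as in Ref. 22. Fix $y$, and let $x_0$ and $k$ satisfy (6.2) with $k$ large. For every $E$, one of $\Lambda_k(x_0)$ and $\Lambda_k(y)$ is regular. Applying (6.1) to $\Pi_E$ in the corresponding variable gives $|\Pi_E(x_0,y)|\le e^{-\beta m_1L_k/2}$ for $\mu$-almost every $E$. Therefore
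$$\sup_{s\in\mathbb R}|\langle x_0|e^{-isH}|y\rangle|\le\mu(\mathbb R)\,e^{-\beta m_1L_k/2}.$$
Since $L_k\ge c|x_0|^{2/3}$, this proves (c). $\square$
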